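\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\cyl}{cyl}

\begin{document}

\title[Cylindrical flows in arbitrary codimension]{Ancient asymptotically cylindrical flows and uniqueness in arbitrary codimension}
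\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that mean curvature flow through cylindrical singularities is unique in every dimension and codimension. If a unit-regular Brakke flow starting from a closed submanifold $M^n\subset\R^N$ has only multiplicity one cylindrical singularities, then it is the only unit-regular flow starting from $M$, and its support is the entire Ambrosio-Soner level set flow. The proof rests on a classification. We show that every ancient unit-regular integral Brakke flow in $\R^N$ with a cylindrical blowdown lies in an affine $(n+1)$-plane, and thus appears on the list of Bamler-Lai. When the spherical factor has dimension at least two, we also remove the assumption of unit-regularity.

The main difficulty is that the avoidance principle fails in higher codimension. We replace it by a weighted stability estimate, which bounds the distance from an arbitrary weak set flow to the given flow, and which follows from two Liouville theorems on the singularity models.
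\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A family of $n$-dimensional submanifolds $M_t\subset\R^N$ moves by mean curvature if $\partial_t x=\mathbf{H}(x)$. A closed submanifold becomes singular in finite time. The flow can then be continued in a weak sense, but in general in more than one way. The basic singularities are modeled on the round shrinking cylinders
\begin{equation}
\Cy_k=\left\{S^{n-k}\big(\sqrt{-2(n-k)t}\big)\times\R^k\right\}_{t<0},\qquad 0\le k\le n-1,
\end{equation}
which we regard as multiplicity one flows in $\R^{n+1}\subseteq\R^N$. To understand a flow near such a singularity, one has to classify the ancient solutions that resemble $\Cy_k$ in the distant past.

For hypersurfaces this has been accomplished. After the work of Angenent-Daskalopoulos-Sesum \cite{ADS} and Brendle-Choi \cite{BC} on noncollapsed two-convex solutions, the case $k=1$ was settled by Choi-Haslhofer-Hershkovits \cite{CHH} for $n=2$ and by Choi-Haslhofer-Hershkovits-White \cite{CHHW} for $n\ge3$. Recently, Bamler-Lai \cite{BL1,BL2} settled all $k$; see also \cite{CH}. It follows that cylindrical singularities of hypersurfaces have mean-convex neighborhoods, and hence, by Hershkovits-White \cite{HW1}, that the flow through them is unique.

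That last step relies on the avoidance principle, which is false for $N>n+1$. The goal of this paper is to prove both the classification and the uniqueness theorem for all $N$.

\subsection{Ancient asymptotically cylindrical flows}

We work with $n$-dimensional integral Brakke flows $\M=\{\mu_t\}$; see Section \ref{sec_prelim}. Such a flow is \emph{unit-regular} if it is smooth in a two-sided space-time neighborhood of every point of density one. We write $\D_\lambda(x,t)=(\lambda x,\lambda^2t)$.

\begin{definition}[ancient asymptotically cylindrical flow]
An ancient integral Brakke flow $\M$ in $\R^N$ is \emph{asymptotically cylindrical of type $k$} if $\D_{\lambda_j}\M$ converges to a rotation of $\Cy_k$ for some sequence $\lambda_j\to0$.
\end{definition}

In contrast to \cite{CHHW,BL2}, unit-regularity is not part of this definition. We take the following result as our starting point.\footnote{It is stated in \cite{BL2} under the hypothesis that $\D_\lambda\M$ converges as $\lambda\to0$. This follows from convergence along a sequence, by uniqueness of cylindrical tangent flows at infinity \cite{CM1,BL1}.}

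\begin{theorem}[{classification for hypersurfaces by Bamler-Lai \cite[Sec. 1.2]{BL2}}]\label{thm_BL}
Every unit-regular ancient asymptotically cylindrical flow in $\R^{n+1}$ agrees, on its interval of definition, with a round shrinking cylinder, or with an ancient oval, a bowl soliton, or a flying wing translator from \cite{HIMW}, each possibly times a Euclidean factor.
\end{theorem}

A \emph{model flow of type $k$} is a flow of type $k$ from this list, placed isometrically in an affine $(n+1)$-plane of $\R^N$. Model flows are defined for all $t\in\R$ and are empty after their extinction time.

\begin{theorem}[classification in arbitrary codimension]\label{thm_class}
Let $\M=\{\mu_t\}$ be an ancient asymptotically cylindrical flow of type $k$ in $\R^N$.
\begin{enumerate}[(a)]
\item If $\M$ is unit-regular, then it agrees with a model flow on its interval of definition.
\item If $k\le n-2$, then, whether or not $\M$ is unit-regular, there are a model flow $\{\nu_t\}$ and a time $T_*\in(-\infty,\infty]$ such that $\mu_t=\nu_t$ for $t<T_*$ and $\mu_t=0$ for $t>T_*$.
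\end{enumerate}
\end{theorem}

The conclusion of (b) is optimal, since a Brakke flow may be cut off at any time. The range $k\le n-2$ includes the case $k=1$, $n\ge3$ of \cite{CHHW}, so in that case both the restriction on the codimension and unit-regularity are removed. For $k=n-1$ we do not know how to remove unit-regularity.

\subsection{Applications of the classification}

A point $X_0$ is a \emph{cylindrical singularity of type $k$} if some tangent flow at $X_0$ is a rotation of $\Cy_k$. A \emph{limit flow} at $X_0$ is a limit of flows $\D_{1/r_j}(\M-X_j)$ with $X_j\to X_0$ and $r_j\to0$. In higher codimension the mean curvature has no sign, and mean-convexity takes the following form.

\begin{theorem}[mean-convex neighborhoods]\label{thm_nbd}
Let $\M$ be a unit-regular integral Brakke flow in $\R^N$ with finite entropy, and let $X_0=(x_0,t_0)$ be a cylindrical singularity of type $k$. Then every limit flow at $X_0$ is empty, a static plane, or a model flow of type at most $k$. Moreover, $X_0$ has a compact neighborhood $U$ such that:
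\begin{enumerate}[(a)]
\item All singularities in $U$ are cylindrical, and $\mathbf H\neq0$ at all regular points in $U$.
\item The support of $\M$ in $U$ is the graph $\{(x,u(x)):x\in W\}$ of a continuous function on a set $W\subset\R^N$, and $W$ is a topological $(n+1)$-manifold near $x_0$.
\end{enumerate}
\end{theorem}

Let $M\subset\R^N$ be a smooth closed embedded $n$-dimensional submanifold. A \emph{flow starting from $M$} is a unit-regular integral Brakke flow on an interval $[0,T_1)$ that agrees for small times with the classical evolution of $M$. Elliptic regularization produces one with $T_1=\infty$ \cite{Il,W3,W4}. We denote by $F_t(M)$ the level set flow of Ambrosio-Soner \cite{AS}. It contains the support of every Brakke flow with initial condition $M$ \cite[Thm. 5.4]{AS}. Our main application is the following.

\begin{theorem}[uniqueness]\label{thm_unique}
Let $\M$ be a flow starting from $M\subset\R^N$, and suppose that all its singularities up to and including time $T<T_1$ are cylindrical. Then:
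\begin{enumerate}[(a)]
\item For $t\in[0,T]$, the time $t$ slice of the support of $\M$ equals $F_t(M)$.
\item Every flow starting from $M$ that is defined beyond time $T$ agrees with $\M$ on $[0,T]$.
\end{enumerate}
The hypothesis, and hence the conclusion, also holds for some larger $T$.
\end{theorem}

Nothing is assumed about the singularities of the competing flow. Theorem \ref{thm_unique} (uniqueness) follows from a quantitative statement. Set $\|(x,t)\|=\max\{|x|,|t|^{1/2}\}$, identify $\M$ with its support, and for any $X\in\R^N\times\R$ define the \emph{distance} and the \emph{scale}
\begin{equation}\label{eq_drho}
d(X)=\inf_{Y\in\M}\|X-Y\|,\qquad \rho(X)=\inf_{Y\in\M}\left(\|X-Y\|+\frac1{|A|(Y)}\right).
\end{equation}
Here $A$ is the second fundamental form, and $|A|=\infty$ at singular points. Weak set flows are defined in Section \ref{sec_tools}; they include level set flows and supports of integral Brakke flows.

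\begin{theorem}[stability]\label{thm_stab}
Let $\M$ and $T$ be as in Theorem \ref{thm_unique}, and let $p>1$. There is a constant $C=C(\M,T,p)$ with the following property. If a closed set $\K\subset\R^N\times[0,\infty)$ is a weak set flow for $t>0$, and its initial slice lies within distance $\delta\in[0,1]$ of $M$, then
\begin{equation}
d\,\rho^p\le C\delta\qquad\text{on }\K\cap\{t\le T\}.
\end{equation}
\end{theorem}

Thus $d=O(\delta)$ away from the singular set, even after singularities have occurred. Since $d\le\rho$, we also get $d=O(\delta^\alpha)$ everywhere, for every $\alpha<1/2$. Concentric round spheres show that this fails for $\alpha>1/2$.

\begin{corollary}[well-posedness]\label{cor_wp}
Suppose that a flow $\M$ starting from $M$ is defined on $[0,\infty)$ and has only cylindrical singularities. Let $M^j\to M$ smoothly in $\R^N$, and let $\M^j$ be flows on $[0,\infty)$ starting from $M^j$. Then $\M^j\to\M$, and for large $j$ the flow $\M^j$ has only cylindrical singularities and is unique.
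\end{corollary}

For example, flows of closed mean-convex hypersurfaces in $\R^{n+1}$ have only cylindrical singularities \cite{W5}. Hence every small perturbation in $\R^N$ of such a hypersurface has a unique flow through all of its singularities.

\subsection{Relationship with prior results}

Colding-Minicozzi \cite[Thm. 0.9]{CM2} proved that a \emph{smooth} ancient flow with a cylindrical blowdown has codimension one. This gave a classification of smooth flows of type $1$ in \cite{CHHW}, where it is pointed out that smoothness has to be removed before the result applies to limit flows. Bamler-Lai prove rigidity of cylinders and uniqueness of cylindrical blowdowns in every codimension \cite{BL1}, and they remark in \cite[Sec. 1.2]{BL2}, with reference to \cite{CM2}, that their discussion extends to higher codimension. Theorem \ref{thm_class}(a) and the resulting description of limit flows are therefore anticipated by them. Our contribution there is a short proof of the codimension reduction for flows that may be singular.

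To our knowledge, Theorem \ref{thm_class}(b) is new even for hypersurfaces, and Theorems \ref{thm_unique} and \ref{thm_stab} are new for $N>n+1$. In higher codimension, the level set flow was known to agree with the classical flow while the latter exists \cite{AS}, also for Reifenberg flat initial data \cite{He}. Under quadratic curvature pinching, canonical neighborhoods and flows with surgery were obtained in \cite{Na,LN}.

\subsection{Outline of the proofs}

In Section \ref{sec_prelim}, we collect the known results that we use. In Section \ref{sec_tools}, we develop tools for weak set flows.

In Section \ref{sec_coarse}, we prove a flatness statement near cylinders. As in \cite{CM2}, the key fact is that caloric functions of subquadratic growth on a shrinking cylinder are affine. The possibly singular part of the flow is controlled by the maximum principle alone.

In Section \ref{sec_class}, we prove Theorem \ref{thm_class}. For (b), we show that every integral Brakke flow of entropy less than $3/2$ is dominated by a unit-regular one with the same entropy bound.

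In Section \ref{sec_models}, we describe limit flows and prove two Liouville theorems on model flows: one for subsolutions of the Jacobi equation, and one for weak set flows.

In Section \ref{sec_app}, we prove the applications. For stability, we blow up at a maximum of $e^{-Lt}d\rho^p$. According to whether $d\ll\rho$ or $d\sim\rho$ at that point, the limit violates the first or the second Liouville theorem. The idea of weighting the difference of two flows by a power of the scale, and of reducing the estimate to a vanishing theorem on ancient solutions, comes from the work of Bamler-Kleiner on Ricci flow \cite{BK}. The second Liouville theorem lets us keep the estimate at arbitrarily small scales, so no high curvature region has to be cut out.

\section{Preliminaries and notation}\label{sec_prelim}

Fix $1\le n<N$. An \emph{integral Brakke flow} is a family $\M=\{\mu_t\}_{t\in I}$ of Radon measures on $\R^N$ such that, for almost every $t$, the measure $\mu_t$ is integer $n$-rectifiable with first variation given by some $\mathbf H\in L^2_{\rm loc}(\mu_t)$, and
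\[
\int\varphi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\left(\partial_t\varphi+D\varphi\cdot\mathbf H-\varphi|\mathbf H|^2\right)d\mu_t\,dt
\]
for $t_1<t_2$ and $0\le\varphi\in C^1_c$. The symbol $D$ denotes spatial derivatives. The interval $I$ is open, except for flows starting from a submanifold. The Gaussian density ratios at $X_0=(x_0,t_0)$ are
\[
\Theta(X_0,r)=\int(4\pi r^2)^{-n/2}e^{-|x-x_0|^2/4r^2}\,d\mu_{t_0-r^2}.
\]
Their supremum over all $X_0$ and $r$ is the \emph{entropy} $\Ent[\M]$, and their limit as $r\to0$ is the \emph{density}. We have $1<\Ent[\Cy_k]\le4/e<3/2$ for $k\le n-2$, and $3/2<\Ent[\Cy_{n-1}]<2$. We use the letter $\M$ also for the space-time support, and $M_t$ for its slices. A point of $\M$ is \emph{regular} if, in a two-sided neighborhood, $\mu_t$ is the area measure of a smooth embedded flow.

We write $\M^j\to\M$ if the time intervals of $\M^j$ exhaust that of $\M$ and the measures $d\mu^j_t\,dt$ converge weakly. This notion is metrizable. The measure $d\mu_t\,dt$ determines the one-sided limits $\mu_t^-\ge\mu_t\ge\mu_t^+$, and hence the support and the densities. We use the following standard facts.

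\begin{enumerate}[label=(P\arabic*)]
\item\label{P_mon} \emph{Monotonicity} \cite{Hu2,W1}. If the area ratios are bounded, then $\Theta(X_0,r)$ is nondecreasing in $r$. In general the same holds after inserting the cutoff $\big(1-R^{-2}(|x-x_0|^2+2n(t-t_0))\big)_+^3$. The support consists of the points of density at least one. Tangent flows and blowdowns of flows with finite entropy are selfsimilar for $t<0$.

\item\label{P_cpt} \emph{Compactness} \cite{Il,W3,SW}. Integral Brakke flows with uniform local mass bounds subconverge to an integral Brakke flow, and their supports converge in the local Hausdorff sense. If the flows are unit-regular, then so is the limit, and the convergence is smooth near its regular points.

\item\label{P_reg} \emph{Local regularity up to the final time} \cite{Br,W3,ST}. There is an $\eps>0$ with the following property. If $\Ent[\M]\le3/2$, $X=(x,t)\in\M$ and $\Theta(X,r)\le1+\eps$, then in $B(x,\eps r)\times(t-\eps^2r^2,t)$ the flow is smooth with multiplicity one and $|A|\le1/(\eps r)$, and it extends smoothly to time $t$. This does not require unit-regularity, and there is a version for localized density ratios.

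\item\label{P_strat} \emph{Stratification} \cite{W1}. For each $t$, the set of $x\in M_t$ such that no tangent flow at $(x,t)$ splits off $\R^{m+1}$ at negative times has Hausdorff dimension at most $m$.

\item\label{P_CIM} \emph{Rigidity in codimension one} \cite{CIM}. If integral varifold shrinkers in $\R^{n+1}$ with uniformly bounded entropy converge to a multiplicity one round cylinder, then all but finitely many of them are rotations of this cylinder.
\end{enumerate}

A model flow $\N$ of type $k$, lying in the $(n+1)$-plane $\Pi$ and with extinction time $T_e\le\infty$, has the following properties.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M_smooth} For $t<T_e$ the slice $N_t$ is smooth, connected and convex, with $H=|\mathbf H|>0$. For each $\tau<T_e$, the curvature is bounded on $\N\cap\{t\le\tau\}$.
\item\label{M_sing} If $T_e<\infty$, then $N_{T_e}$ is an affine subspace of dimension $l\le k$, consisting of cylindrical singularities of type $l$. We have $l=k$ only if $\N$ is a round cylinder.
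\item\label{M_graph} The support of $\N$ is the graph $\{(x,u(x)):x\in\Pi\}$ of a continuous function $u:\Pi\to\R$, the \emph{arrival time}.
\end{enumerate}

Indeed, convexity and the curvature bound are part of the description in \cite[Sec. 1.2]{BL2}, and ovals shrink to round points \cite{Hu1}. The enclosed convex sets are strictly decreasing and have no common point. They exhaust $\Pi$ as $t\to-\infty$ because the blowdown is a cylinder.

\section{Tools for weak set flows}\label{sec_tools}

\subsection{Maximum principle}

For an $n$-dimensional linear subspace $S\subset\R^N$, let $P_S$ be the orthogonal projection onto $S$, and set
\[
\Box_Sf=\partial_tf-\tr_SD^2f.
\]
Along a smooth flow with tangent plane $S$, this is the heat operator $\partial_t-\Delta$ applied to the restriction of $f$. The next definition is a test function version of the notion in \cite{AS}; compare \cite{HW2} for hypersurfaces.

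\begin{definition}[weak set flow]
A relatively closed subset $\K$ of an open set $U\subseteq\R^N\times\R$ is a \emph{weak set flow in $U$} if, whenever $f\in C^2$ and $f|_\K$ has a local maximum at $X\in U$, there is an $n$-plane $S$ with $\Box_Sf(X)\ge0$. If $U$ is not mentioned, it is all of space-time.
\end{definition}

It suffices to test strict local maxima, since we can subtract $|x-x_0|^4+|t-t_0|^2$ from $f$. We denote the slices of $\K$ by $K_t$.

\begin{lemma}[basic properties]\label{lem_basic}
\leavevmode
\begin{enumerate}[(a)]
\item The plane $S$ can be chosen orthogonal to $Df(X)$. If $\K\subseteq\Pi\times\R$ for an affine subspace $\Pi$, it can at the same time be chosen parallel to $\Pi$.
\item If $\K$ is a weak set flow, then so is the truncation $\K\cap\{t\le\tau\}$.
\item Translates, parabolic dilates and local Hausdorff limits of weak set flows are weak set flows.
\item Supports of integral Brakke flows, and level set flows, are weak set flows in the interior of their time intervals.
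\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume $f(X)=0$, and allow $\Pi=\R^N$. For each $\beta>0$, the function $f+\beta f^2+\beta\dist(x,\Pi)^2$ has a local maximum on $\K$ at $X$. Hence some plane $S_\beta$ satisfies
\[
\Box_{S_\beta}f\ge2\beta\left(|P_{S_\beta}Df|^2+\tr_{S_\beta}P_{\Pi^\perp}\right)
\]
at $X$. Take a subsequential limit of $S_\beta$ as $\beta\to\infty$.

(b) If $f$ has a strict local maximum on the truncation at $X$, then $f-j(t-\tau)_+^3$ has local maxima on $\K$ at points $X_j\to X$. There $\Box_{S_j}f\ge0$ for some $S_j$, and we pass to the limit.

(c) The invariance is clear. A strict local maximum on the limit is a limit of local maxima on the approximating sets, and we conclude as in (b).

(d) Suppose $f|_\M$ has a strict local maximum at $X$, and $\Box_Sf<0$ for all $S$ on a small closed box $Q$ around $X$. After adding a constant, $f(X)>0$ and $f<0$ on $\M\cap\partial Q$. Let $\varphi$ be $f_+^3$ times a cutoff supported in $Q$ and equal to one near $\M\cap Q\cap\{f\ge0\}$. Then $\Box_S\varphi\le0$ on $\M$ for all $S$. By Brakke's inequality and the first variation formula, $\int\varphi\,d\mu_t$ is nonincreasing. It therefore vanishes identically, contradicting $X\in\M$.

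The level set flow $\K$ is the zero set of a nonnegative viscosity solution $\psi$ of $\partial_t\psi=\min_{S\perp D\psi}\tr_SD^2\psi$ \cite{AS}. This equation is invariant under increasing reparametrizations of $\psi$, so $1-\chi_\K=\sup_j\min\{j\psi,1\}$ is a supersolution. If $f|_\K$ has a local maximum at $X$, then $f-f(X)$ touches $1-\chi_\K$ from below at $X$. This gives the required inequality.
\end{proof}

We will repeatedly use that $\Box_S$, for every $S$, annihilates the affine functions of $x$ and the functions
\[
q_{X_0}(x,t)=|x-x_0|^2+2n(t-t_0).
\]

\begin{lemma}[maximum principle]\label{lem_max}
Let $\K$ be closed and a weak set flow for $t>t_1$. Let $X_0=(x_0,t_0)\in\K$ with $t_0>t_1$, and let $B$ be a ball containing $x_0$. If $\Box_Sf\le0$ on $\overline B\times[t_1,t_0]$ for all $S$, then $f\ge f(X_0)$ at some point of $\K$ in $(\overline B\times\{t_1\})\cup(\partial B\times[t_1,t_0])$. In particular,
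\begin{equation}\label{eq_sphere}
\dist(x_0,K_{t_1})\le\sqrt{2n(t_0-t_1)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem_basic}(b), the maximum of $f-\eps t$ over $\K\cap(\overline B\times[t_1,t_0])$ is attained on the indicated part of the boundary. Let $\eps\to0$. For \eqref{eq_sphere}, take $f=-q_{X_0}$ and $B$ large.
\end{proof}

The next observation, in the spirit of Bony's propagation of maxima, will take the place of the strong maximum principle.

\begin{lemma}[removing a drift]\label{lem_drift}
Let $\Z\subset\R^N\times\R$ be closed. Suppose that for each $X\in\Z$ there are an $n$-plane $V$ and a constant $C$ such that
\begin{equation}\label{eq_drift}
\Box_Vg(X)\ge-C|P_VDg(X)|
\end{equation}
whenever $g\in C^2$ and $g|_\Z$ has a strict local maximum at $X$. Then $\Z$ is a weak set flow.
\end{lemma}

\begin{proof}
Assume $g(X)=0$. Applying \eqref{eq_drift} to $g+\beta g^2$ gives $\Box_Vg\ge2\beta|P_VDg|^2-C|P_VDg|$ at $X$ for all $\beta>0$. Hence $P_VDg(X)=0$ and $\Box_Vg(X)\ge0$.
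\end{proof}

\subsection{Linearization along a smooth flow}

We first record a version of a computation from \cite{AS}. Consider a smooth embedded flow, and set $s(x,t)=\dist(x,M_t)$. At a point where $s>0$ is small, let $y\in M_t$ be the nearest point, $V=T_yM_t$ and $\nu=Ds$. For an $n$-plane $S$ define $a,b\geq0$ by
\[
a=|P_S\nu|,\qquad b^2=\tr_S(P_{V^\perp}-\nu\otimes\nu).
\]
Note that $a^2+b^2=\frac12|P_S-P_V|^2$.

\begin{lemma}[distance function]\label{lem_dist}
There are $s_0>0$ and $C<\infty$, depending only on local bounds for the curvature and the normal injectivity radius, such that for $0<s\le s_0$ we have
\begin{equation}\label{eq_dist}
\Box_Ss\le|A|^2(y,t)\,s+C(s^2+a^2)-\frac{b^2}{2s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n\in V$ be orthonormal eigenvectors of $\langle A,\nu\rangle$, with eigenvalues $\kappa_i$. Then
\[
\partial_ts=-\sum_i\kappa_i,\qquad D^2s=-\sum_i\frac{\kappa_i}{1-s\kappa_i}\,e_i\otimes e_i+\frac1s\left(P_{V^\perp}-\nu\otimes\nu\right).
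\]
Since $\sum_i(1-|P_Se_i|^2)=a^2+b^2$, this yields
\[
\Box_Ss\le s\sum_i\frac{\kappa_i^2}{1-s\kappa_i}+C(a^2+b^2)-\frac{b^2}{s}.
\]
The assertion follows from $\sum_i\kappa_i^2\le|A|^2$.
\end{proof}

\begin{definition}[Jacobi subsolution]
An upper semicontinuous function $v\ge0$ on an open subset of the regular part of a flow is a \emph{Jacobi subsolution} if the following holds. Whenever $\phi\in C^2$ and $v-\phi$ has a local maximum at a point $Y$ with $v(Y)>0$, we have $(\partial_t-\Delta)\phi\le|A|^2v$ at $Y$.
\end{definition}

Given nonnegative functions $v_j$ on sets $\K^j$, their \emph{upper limit} at $Y$ is the supremum of all subsequential limits of $v_j(X_j)$ with $X_j\in\K^j$ and $X_j\to Y$. It is zero if there is no such subsequence. This is the half-relaxed limit of Barles-Perthame, and it is upper semicontinuous. By the standard stability of viscosity subsolutions \cite[Sec. 6]{CIL}, an upper limit of locally uniformly bounded Jacobi subsolutions on smoothly converging flows is a Jacobi subsolution.

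\begin{proposition}[linearization]\label{prop_lin}
Let $\M^j\to\N$ be unit-regular integral Brakke flows, with distance functions $d_j$ as in \eqref{eq_drho}. Let $U$ be an open set that contains no singular point of $\N$, let $\K^j$ be weak set flows in $U$, and let $0<\delta_j\to0$. Suppose that the functions $d_j/\delta_j$ on $\K^j$ are uniformly bounded on compact subsets of $U$. Then their upper limit $v$ is a Jacobi subsolution on $\N\cap U$.
\end{proposition}

\begin{proof}
Let $v-\phi$ have a strict local maximum at $Y\in\N\cap U$, with $v(Y)>0$. Near $Y$ the flows $\M^j$ have uniformly bounded speed. Hence $s_j(x,t)=\dist(x,M^j_t)$ satisfies $d_j\le s_j\le d_j+Cd_j^2$ there, and $v$ is also the upper limit of $s_j/\delta_j$.

Pass to a subsequence that realizes $v(Y)$. Let $X_j$ maximize $s_j/\delta_j-\phi$ over the part of $\K^j$ in a small compact neighborhood of $Y$. Every accumulation point of $X_j$ lies on $\N$, and there $v-\phi\ge(v-\phi)(Y)$. It follows that $X_j\to Y$ and $s_j(X_j)/\delta_j\to v(Y)>0$. In particular, $s_j$ is smooth near $X_j$.

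By Lemma \ref{lem_basic}(a) there are planes $S_j\perp D(s_j-\delta_j\phi)$ with $\Box_{S_j}(s_j-\delta_j\phi)\ge0$ at $X_j$. The orthogonality gives $a_j=O(\delta_j)$, so Lemma \ref{lem_dist} (distance function) yields
\[
\delta_j\Box_{S_j}\phi+\frac{b_j^2}{2s_j}\le|A_j|^2s_j+O(\delta_j^2).
\]
Thus $b_j=O(\delta_j)$, and $S_j$ converges to the tangent plane of $\N$ at $Y$. Divide by $\delta_j$ and let $j\to\infty$.
\end{proof}

\section{Coarse properties of asymptotically cylindrical flows}\label{sec_coarse}

\subsection{Entropy}

\begin{lemma}[{entropy bound, c.f. \cite[Sec. 4.1]{CHHW}}]\label{lem_ent}
An ancient asymptotically cylindrical flow of type $k$ has entropy at most $\Ent[\Cy_k]$.
\end{lemma}

\begin{proof}
Fix $X_0$, $r$ and $a>0$. Apply the localized monotonicity formula \ref{P_mon} with $R=a/\lambda_j$ between the times $-\lambda_j^{-2}$ and $t_0-r^2$. Letting $j\to\infty$ gives $\Theta(X_0,r)\le(1+2n/a^2)^3\Ent[\Cy_k]$. Now let $a\to\infty$.
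\end{proof}

\subsection{Flatness near cylinders}

Let $Q_r=\overline B(0,r)\times[-r^2,0)$. We measure how far a flow is from having codimension one by
\[
e(\M,r)=\inf_\Pi\ \sup\{\dist(x,\Pi):(x,t)\in\M\cap Q_r\},
\]
where $\Pi$ ranges over affine $(n+1)$-planes. This is nondecreasing in $r$, and $e(\M,r)\le r$.

\begin{proposition}[flatness]\label{prop_flat}
Let $\M^j$ be unit-regular integral Brakke flows on $(-\infty,0)$ with $\M^j\to\Cy_k$. Suppose that
\begin{equation}\label{eq_growth}
e(\M^j,r)\le2r^{3/2}e(\M^j,1)\qquad\text{for all }r\ge1.
\end{equation}
Then $e(\M^j,1)=0$ for all large $j$.
\end{proposition}

\begin{proof}
Suppose towards a contradiction that $\eps_j:=e(\M^j,1)>0$ along a subsequence. Write $x=(y,z)\in\R^{n+1}\times\R^{N-n-1}$, so that $\Cy_k\subset\{z=0\}$. For each $r$ we have $\sup_{\M^j\cap Q_r}|z|\to0$. This follows from the convergence of supports, together with \eqref{eq_sphere} for times close to $0$.

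Choose affinely independent points $y_0,\dots,y_{n+1}$ with $|y_i|<1$ on a slice of $\Cy_k$ at some time $t_*\in(-1,0)$. For each integer $m\ge0$, the sets $\M^j\cap Q_{2^m}$ contain points converging to $((2^my_i,0),4^mt_*)$. Hence optimal planes for $e(\M^j,2^m)$ converge to $\{z=0\}$. For $j\geq j(m)$ they are graphs of affine maps $L_{j,m}$, and \eqref{eq_growth} gives
\[
|z-L_{j,m}(y)|\le4\cdot2^{3m/2}\eps_j\qquad\text{on }\M^j\cap Q_{2^m}.
\]
Evaluating this for $m$ and $m+1$ at the $n+2$ points just mentioned, we get
\[
|L_{j,m+1}(y)-L_{j,m}(y)|\le C2^{3m/2}\eps_j\left(1+2^{-m}|y|\right)
\]
for large $j$, with $C$ independent of $m$. Summing over the scales, we see that the affine maps $h_j(x)=\eps_j^{-1}(z-L_{j,0}(y))$ satisfy
\begin{equation}\label{eq_hgrowth}
\limsup_{j\to\infty}\ \sup_{\M^j\cap Q_r}|h_j|\le Cr^{3/2}\qquad\text{for all }r\ge1.
\end{equation}

Affine functions solve the heat equation along a smooth flow, and $\M^j\to\Cy_k$ smoothly on compact subsets of $\{t<0\}$. By interior estimates, a subsequence of $h_j|_{\M^j}$ converges locally smoothly to a solution $h$ of the heat equation on $\Cy_k$ with $|h(X)|\le C(1+\|X\|)^{3/2}$. The derivatives of $h$ also grow at most polynomially in space.

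On the time $-1$ slice of $\Cy_k$, the operator $-\Delta+\frac12x^\top\cdot\nabla$ has the eigenvalues
\[
\frac{i(i+n-k-1)}{2(n-k)}+\frac l2\qquad(i,l\ge0),
\]
where $l=0$ if $k=0$. The only ones below $1$ are $0$ and $\frac12$, and their eigenfunctions are the constants and the linear functions of $y$. Expand $h(\sqrt{-t}\,\cdot,t)$ in Gaussian $L^2$. By the heat equation, the coefficient of an eigenfunction with eigenvalue $\lambda$ is a constant times $(-t)^\lambda$. The growth bound forces it to vanish if $\lambda>3/4$. Hence $h=L(y)$ for an affine map $L$.

Let $g_j$ be a component of $\pm(h_j-L)$. It is affine, satisfies \eqref{eq_hgrowth}, and tends to zero locally uniformly on $M^j_{-2}$. Given $\eta>0$, choose $R\geq2$ so large that $g_j\le\eta R^2$ on $\M^j\cap Q_R$ for large $j$. Apply Lemma \ref{lem_max} (maximum principle) to $g_j-\eta(|x|^2+2nt)$ on $B(0,R)$, starting at time $-2$. This gives
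\[
\limsup_{j\to\infty}\ \sup_{\M^j\cap Q_1}g_j\le(4n+1)\eta.
\]
As $\eta$ was arbitrary, $\M^j\cap Q_1$ lies within distance $o(\eps_j)$ of the plane $\{z=L_{j,0}(y)+\eps_jL(y)\}$. This contradicts the definition of $\eps_j$.
\end{proof}

Fix a metric for weak convergence of Radon measures on $\R^N\times(-2,-1)$. Let $\cyl_k(\M,r)$ be the distance in this metric from $\D_{1/r}\M$ to the set of rotations of $\Cy_k$. It depends continuously on $\M$ and $r$.

\begin{corollary}[{rigidity, c.f. \cite{CM2,BL1}}]\label{cor_rigid}
For each $\Lambda<\infty$ there is an $\eps_\Lambda>0$ with the following property. If a unit-regular integral Brakke flow $\M$ is selfsimilar for $t<0$, with $\Ent[\M]\le\Lambda$ and $\cyl_k(\M,1)\le\eps_\Lambda$, then it is a rotation of $\Cy_k$.
\end{corollary}

\begin{proof}
Otherwise there are counterexamples $\M^j\to\Cy_k$. Selfsimilarity gives $e(\M^j,r)=re(\M^j,1)$, so $e(\M^j,\cdot)\equiv0$ for large $j$ by Proposition \ref{prop_flat} (flatness). Thus, for $t<0$, the flow $\M^j$ lies in an $(n+1)$-plane, which contains the origin by selfsimilarity. After small rotations these planes all equal $\R^{n+1}$, and we have a contradiction with \ref{P_CIM}.
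\end{proof}

\section{Classification of ancient asymptotically cylindrical flows}\label{sec_class}

\subsection{The unit-regular case}

\begin{proof}[Proof of Theorem \ref{thm_class}(a)]
Shift any given time in the interval of definition to $0$. By Lemma \ref{lem_ent} (entropy bound), Corollary \ref{cor_rigid} (rigidity) applies to the blowdowns of $\M$ with $\Lambda=2$.

We claim that $\cyl_k(\M,r)\to0$ as $r\to\infty$. This continuous function has lower limit zero. If the claim failed, it would take some fixed value in $(0,\eps_2]$ along a sequence $r_j\to\infty$, and the corresponding blowdown would contradict rigidity. Hence all blowdowns are rotations of $\Cy_k$.

Suppose that $e(\M,r)>0$ for some, and hence all large, $r$. Since $e(\M,r)\le r$, we can choose $r_j\ge j$ with
\[
r_j^{-3/2}e(\M,r_j)\ge\tfrac12\sup_{r\ge j}r^{-3/2}e(\M,r)>0.
\]
The flows $\D_{1/r_j}\M$ satisfy \eqref{eq_growth} and subconverge to a rotation of $\Cy_k$. This contradicts Proposition \ref{prop_flat} (flatness).

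So the affine hull of the spatial projection of $\M\cap Q_r$ has dimension at most $n+1$ for every $r$. Since the time we shifted to $0$ was arbitrary, all of $\M$ lies in one affine $(n+1)$-plane. It is a unit-regular ancient asymptotically cylindrical flow in that plane, and Theorem \ref{thm_BL} applies.
\end{proof}

\subsection{The general case}

We say that one flow \emph{dominates} another if its space-time measure is at least as large.

\begin{proposition}[unit-regular completion]\label{prop_compl}
Let $n\ge2$ and $\Lambda<3/2$. Every integral Brakke flow on $\R$ with entropy at most $\Lambda$ is dominated by a unit-regular integral Brakke flow with entropy at most $\Lambda$.
\end{proposition}

\begin{proof}
By \ref{P_cpt}, among the dominating integral Brakke flows with entropy at most $\Lambda$ there is one, $\M=\{\mu_t\}$, that maximizes $\iint e^{-|x|^2-t^2}d\mu_t\,dt$. We show that it is unit-regular. Fix $t_0$. Let $G\subseteq M_{t_0}$ be the set of points of density one, and let $E\subseteq G$ be the set of those that are not regular. Suppose towards a contradiction that $E\ne\emptyset$.

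By \ref{P_reg}, the set $G$ is a smooth $n$-dimensional submanifold, it is relatively open in $M_{t_0}$, and $\mu_{t_0}^-\llcorner G=\Hh^n\llcorner G$. We claim that
\begin{equation}\label{eq_small}
\Hh^{n-1}(M_{t_0}\setminus G)=0.
\end{equation}
Indeed, suppose the time $-1$ slice of a tangent flow is $\R^{n-1}\times\gamma$. The tangent cones of the one-dimensional shrinker $\gamma$ have density less than $3/2$, so they are lines, and $\gamma$ is smooth and properly embedded. Its components solve a second order ODE and are planar, hence they are lines or round circles \cite{AL}. The entropy bound leaves only a single line, so the density is one. Now \eqref{eq_small} follows from \ref{P_strat}.

Next, let $x\in E$. There is an $r>0$ such that all points near $(x,t_0)$ have density ratio less than $1+\eps$ at scale $r$. If points of $\M\cap\{t>t_0\}$ accumulated at $(x,t_0)$, then \ref{P_reg}, applied at one of them, would show that $(x,t_0)$ is regular. Hence $\M\cap\{t>t_0\}$ misses a neighborhood of $(x,t_0)$. Consequently $E$ is open in $G$, and $\mu^+_{t_0}$ vanishes near $E$. In particular,
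\begin{equation}\label{eq_drop}
\mu_{t_0}^++\Hh^n\llcorner E\le\mu_{t_0}^-.
\end{equation}
As the regular set is open, $E$ is also closed in $G$. So the boundary of the mod $2$ flat chain $[E]$ is supported in $M_{t_0}\setminus G$. A flat $(n-1)$-chain with $\Hh^{n-1}$-null support vanishes \cite{W2}. Thus $[E]$ is a cycle by \eqref{eq_small}.

There is an integral Brakke flow $\{\sigma_t\}_{t\ge t_0}$ with $\sigma_{t_0}=\Hh^n\llcorner E$ that does not vanish immediately. If $E$ is bounded, elliptic regularization mod $2$ \cite{Il,W4} gives such a flow, which is unit-regular and attains its initial measure continuously. In general, close up $[E]\llcorner B(0,R)$ by a chain in $\partial B(0,R)$, for generic $R$, and take a limit of the resulting flows as $R\to\infty$. By the localized versions of \ref{P_mon} and \ref{P_reg}, near a given point of $E$ these flows are regular with $|A|\le C(t-t_0)^{-1/2}$ for a time independent of $R$. This bound on the speed is integrable, so their supports stay near that point for a definite time. Hence the limit does not vanish immediately.

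Finally, consider the family that equals $\mu_t$ for $t<t_0$, $\mu^-_{t_0}$ for $t=t_0$, and $\mu_t+\sigma_t$ for $t>t_0$. Sums of integral Brakke flows are integral Brakke flows, so by \eqref{eq_drop} this family is one as well. By monotonicity its entropy is at most $\Lambda$. This contradicts the maximality of $\M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}(b)]
Extend $\M$ by zero to all times. By Lemma \ref{lem_ent} (entropy bound) and Proposition \ref{prop_compl} (unit-regular completion), it is dominated by a unit-regular flow $\N=\{\nu_t\}$ with $\Ent[\N]\le\Ent[\Cy_k]<3/2$. Some blowdown of $\N$ dominates a rotation of $\Cy_k$. Since the density ratios of $\Cy_k$ at the origin equal $\Ent[\Cy_k]$, the two coincide. By part (a), $\N$ is a model flow.

For almost every $t<T_e$ we have $\mu_t=\theta_t\,\Hh^n\llcorner N_t$ with $\theta_t\in\{0,1\}$. The first variation formula, applied to vector fields tangent to $N_t$, shows that $\theta_t\in W^{1,1}_{\rm loc}(N_t)$. As $N_t$ is connected, $\theta_t$ is constant. Thus $\mu_t\in\{0,\nu_t\}$ for almost every $t$. A Brakke flow that has vanished stays zero, and $\nu_t$ is continuous in $t$. The assertion follows.
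\end{proof}

\section{Limit flows and Liouville theorems}\label{sec_models}

From now on, all Brakke flows are integral and unit-regular.

\subsection{Limit flows}

The following argument is the one from \cite[Sec. 9]{CHHW} and \cite[Sec. 7]{BL2}, with Theorem \ref{thm_class} as input.

\begin{proposition}[limits below a cylindrical scale]\label{prop_limit}
Let $\M^j$ be flows with entropy at most $\Lambda$, and suppose that $\D_{1/R_j}\M^j$ converges on $\R^N\times\R$ to a rotation of $\Cy_k$ for some $R_j\to\infty$. Then every subsequential limit of $\M^j$ is empty, a static plane, or a model flow of type at most $k$.
\end{proposition}

\begin{proof}
We use induction on $k$, and may assume $\M^j\to\M^\infty$. Let $s_j\ge1$ be minimal such that $\cyl_k(\M^j,r)\le\eps_\Lambda$ for all $r\in[s_j,R_j]$. If $s_j>1$, then $\cyl_k(\M^j,s_j)=\eps_\Lambda$. Since $\Cy_k$ is invariant under dilations, it follows that $R_j/s_j\to\infty$. Hence a subsequential limit $\N$ of $\D_{1/s_j}\M^j$ satisfies $\cyl_k(\N,r)\le\eps_\Lambda$ for all $r\ge1$. By Corollary \ref{cor_rigid} (rigidity) its blowdowns are cylinders, so by Theorem \ref{thm_class} it is a model flow of type $k$.

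If $s_j$ has a bounded subsequence, then $\M^\infty$ is a dilation of $\N$. Suppose now that $s_j\to\infty$, so that $\cyl_k(\N,1)=\eps_\Lambda$. If the origin is not a singular point of $\N$, then $\M^\infty$ is empty or a static plane by \ref{P_cpt}. If it is a singular point, then $\N$ is not a round cylinder, because $\cyl_k(\N,1)>0$. By \ref{M_sing}, the origin is then a cylindrical singularity of type $l<k$. For $\eta_j\to0$ sufficiently slowly, we have $\eta_js_j\to\infty$, and $\D_{1/(\eta_js_j)}\M^j$ subconverges to a rotation of $\Cy_l$. The induction hypothesis applies.
\end{proof}

\begin{corollary}[limit flows]\label{cor_limit}
\leavevmode
\begin{enumerate}[(a)]
\item A limit of model flows is empty, a static plane, or a model flow.
\item Let $\M^j\to\M$ have uniformly bounded entropy, and let $X_j\to X_0$, where $X_0$ is a cylindrical singularity of $\M$ of type $k$. If $r_j\to0$, then every subsequential limit of $\D_{1/r_j}(\M^j-X_j)$ is empty, a static plane, or a model flow of type at most $k$.
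\item If in (b) the points $X_j$ are singularities of $\M^j$, then they are cylindrical for large $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a) and (b), a diagonal argument provides, along a subsequence, the scales $R_j$ required in Proposition \ref{prop_limit}. For (c), let $\mathcal T^j$ be a tangent flow of $\M^j$ at $X_j$. Any subsequential limit $\mathcal T$ of $\mathcal T^j$ is selfsimilar for $t<0$. By a diagonal argument it is also a limit as in (b), and it is singular at the origin by \ref{P_cpt}. So $\mathcal T$ is a model flow that equals its blowdown, i.e. a cylinder. Now apply Corollary \ref{cor_rigid} (rigidity).
\end{proof}

\subsection{The scale on model flows}

The functions $d\le\rho$ from \eqref{eq_drho} scale like lengths and, when finite, are $1$-Lipschitz for $\|\cdot\|$. The zero set of $\rho$ is the singular set. For a static plane or the empty flow, $\rho\equiv\infty$.

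\begin{lemma}[continuity]\label{lem_cont}
Let $\M^j\to\N$, where $\N$ is empty, a static plane, or a model flow. If $X_j\to X$, then $d_j(X_j)\to d(X)$ and $\rho_j(X_j)\to\rho(X)$. In particular, if $\rho_j(0)$ is bounded, then $\N$ is a model flow.

If all $\M^j$ and $\N$ are model flows in the same plane $\Pi$, then the arrival times converge locally uniformly, and smoothly on compact subsets of $\{u<T_e\}$.
\end{lemma}

\begin{proof}
The convergence of $d_j$ is the convergence of supports. If $Y_j\in\M^j$ and $Y_j\to Y$, then $\liminf|A|(Y_j)^{-1}\ge|A|(Y)^{-1}$. This follows from smooth convergence if $Y$ is regular, and is trivial otherwise. Hence $\liminf\rho_j(X_j)\ge\rho(X)$. By \ref{M_sing}, every singular point of $\N$ is a limit of regular points with $|A|\to\infty$. So the infimum defining $\rho$ may be taken over regular points, and smooth convergence gives $\limsup\rho_j(X_j)\le\rho(X)$.

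Suppose that $x_j\to x$ and $|u_j(x_j)-u(x)|\ge\eta>0$. There are also $x_j'\to x$ with $u_j(x_j')\to u(x)$. By the intermediate value theorem, one of the points $(x,u(x)\pm\eta)$ then lies on $\N$, contradicting \ref{M_graph}. Smooth convergence follows from $H>0$ and the implicit function theorem.
\end{proof}

For a model flow we define the \emph{time shift} $w(x,t)=u(x)-t$ on $\Pi\times\R$.

\begin{lemma}[estimates on model flows]\label{lem_model}
There is a constant $C<\infty$ such that every model flow $\N$ satisfies:
\begin{enumerate}[(a)]
\item $H^{-1}\le C\rho$ at all regular points.
\item $|w|\le Cd\rho$ on $\Pi\times\R$.
\item $\rho$ has a positive lower bound on $\{t\le\tau\}$, for each $\tau<T_e$.
\item $\rho(x_j,t_j)\to\infty$ whenever $t_j\to-\infty$ and $|x_j|=O(|t_j|^{1/2})$. In particular, $\rho$ is unbounded on every nonempty weak set flow in $\R^N\times\R$.
\end{enumerate}
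\end{lemma}

\begin{proof}
Suppose (a) or (b) fails. After rigid motions and scaling, we find model flows $\N^j$ in a fixed plane $\Pi$, with $\rho_j(0)=1$, for which the inequality fails at the origin with $C=j$. By Corollary \ref{cor_limit}(a) and Lemma \ref{lem_cont} (continuity), they subconverge to a model flow with $\rho(0)=1$.

In case (a), the origin is a regular point of the limit with $H=0$, which is impossible. In case (b), $|u_j(0)|>jd_j(0)$ and $u_j(0)$ is bounded. So $d_j(0)\to0$, and the origin is a regular point of the limit. Thus the $u_j$ are uniformly Lipschitz near $0$. Comparing with a nearest point of $\N^j$ gives $|u_j(0)|\le d_j(0)^2+Cd_j(0)$, a contradiction.

Assertion (c) follows from \ref{M_smooth}. For (d), the flows $\D_{|t_j|^{-1/2}}\N$ subconverge to a cylinder, whose scale is positive at time $-1$. By Lemma \ref{lem_cont}, $\liminf|t_j|^{-1/2}\rho(x_j,t_j)>0$. A nonempty weak set flow contains such a sequence by \eqref{eq_sphere}.
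\end{proof}

\subsection{Liouville theorems}

In both theorems below, the assumption $p>1$ serves to exclude translations in time. The first is a counterpart of the vanishing theorem in \cite{BK}.

\begin{theorem}[Liouville theorem for Jacobi subsolutions]\label{thm_L1}
Let $p>1$, and let $v$ be a Jacobi subsolution on the regular part of a model flow $\N$. If $v\le\rho^{-p}$, and if $v=0$ on $\{t>\tau\}$ for some $\tau<T_e$, then $v\equiv0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem_model} (estimates on model flows), there is a $c>0$ such that
\begin{equation}\label{eq_vH}
v/H\le C\rho^{1-p},\qquad\text{and}\qquad\rho\ge c\ \text{ on }\{v>0\}.
\end{equation}
Hence $m=\sup v/H$ is finite. Suppose that $m>0$, and choose $Y_j$ with $(v/H)(Y_j)\to m$. By \eqref{eq_vH}, the numbers $\rho(Y_j)$ are bounded above and away from zero. So $\N-Y_j$ subconverges to a model flow that is regular at the origin. Replace $\N$ by this limit, and $v$ by the upper limit of its translates. Then \eqref{eq_vH} and $v\le mH$ still hold, and the set
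\[
\Z=\{v=mH\}
\]
contains the origin. By \eqref{eq_vH} and upper semicontinuity, $\Z$ is closed in space-time, and $\rho$ is bounded on $\Z$. In view of Lemma \ref{lem_model}(d), it suffices to show that $\Z$ is a weak set flow.

Let $g|_\Z$ have a strict local maximum at $X$. As $\beta\to\infty$, the function $g+\beta v/H$ has local maxima on $\N$ at points $X_\beta\to X$ with $v(X_\beta)>0$. Thus, for a suitable constant $c_\beta$, the function $\phi=H(c_\beta-g/\beta)$ touches $v$ from above at $X_\beta$. Since $(\partial_t-\Delta)H=|A|^2H$, at $X_\beta$ we get
\[
0\ge(\partial_t-\Delta-|A|^2)\phi=-\frac H\beta\Big((\partial_t-\Delta)g-2\nabla\log H\cdot\nabla g\Big).
\]
Letting $\beta\to\infty$ gives \eqref{eq_drift}, with $V$ the tangent plane at $X$ and $C=2|\nabla\log H|(X)$. By Lemma \ref{lem_drift} (removing a drift), $\Z$ is a weak set flow.
\end{proof}

For the second theorem we compare with time translates of the model, a device used for hypersurfaces in \cite{HW1,BL1,CH}. It becomes available once the weak set flow is known to lie in the plane of the model.

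\begin{theorem}[Liouville theorem for weak set flows]\label{thm_L2}
Let $p>1$, and let $\N$ be a model flow with distance $d$ and scale $\rho$. If $\K$ is a weak set flow in $\R^N\times\R$ on which $d\rho^p\le1$, then $\K\subseteq\N$.
\end{theorem}

\begin{proof}
We may assume $0\in\Pi$. Since $d\le\rho$, we have $d\le1$ on $\K$.

\emph{Step 1: $\K\subseteq\Pi\times\R$.} Suppose that $X_0=(x_0,t_0)\in\K$ has $a=\dist(x_0,\Pi)>0$. Let $\ell$ be the linear function with $\ell|_\Pi=0$, $|D\ell|=1$ and $\ell(x_0)=a$. Then $|\ell|\le d\le1$ on $\K$. For $h>0$, apply Lemma \ref{lem_max} (maximum principle) to $\ell-\frac a{4nh}q_{X_0}$ on a large ball. We obtain a point $x_h\in K_{t_0-h}$ with
\[
\ell(x_h)-\frac a{4nh}|x_h-x_0|^2\ge\frac a2.
\]
Hence $d(x_h,t_0-h)\ge a/2$ and $|x_h-x_0|^2\le4nh/a$. By Lemma \ref{lem_model}(d), $\rho(x_h,t_0-h)\to\infty$ as $h\to\infty$. This contradicts $d\rho^p\le1$.

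The time shift is now defined on $\K$, and Lemma \ref{lem_model}(b) gives
\begin{equation}\label{eq_w}
|w|\le C\rho^{1-p}\quad\text{and}\quad|w|\le Cd^{1-1/p}\le C\qquad\text{on }\K.
\end{equation}
Let $m(\tau)$ be the supremum of $|w|$ over $\K\cap\{t\le\tau\}$, or zero if this set is empty.

\emph{Step 2: if $\tau+m(\tau)<T_e$, then $m(\tau)=0$.} Suppose that $m=m(\tau)>0$, and truncate $\K$ at time $\tau$. For $(x,t)\in\K$ we have $u(x)\le\tau+m<T_e$. So by Lemma \ref{lem_model}(c) there is a $c>0$ with
\begin{equation}\label{eq_reg}
\rho(x,u(x))\ge c\qquad\text{for all }(x,t)\in\K.
\end{equation}
Choose a sign $\sigma$ and points $X_j\in\K$ with $\sigma w(X_j)\to m$. By \eqref{eq_w}, $\rho(X_j)$ is bounded. Replace $\N$ and $\K$ by subsequential limits of $\N-X_j$ and $\K-X_j$. By Lemma \ref{lem_cont} (continuity), $\N$ is again a model flow, the bounds \eqref{eq_w}, \eqref{eq_reg} and $|w|\le m$ still hold on $\K$, and the closed set
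\[
\Z=\K\cap\{\sigma w=m\}
\]
contains the origin. By \eqref{eq_w}, $\rho$ is bounded on $\Z$. As before, we obtain a contradiction with Lemma \ref{lem_model}(d) once we verify \eqref{eq_drift}.

Extend $u$ to $\R^N$ so that it is constant in the directions normal to $\Pi$. By \eqref{eq_reg}, near every point of $\K$ the function $w$ is smooth and $Du\ne0$. The level sets of $u$ in $\Pi$ move by mean curvature, which means that
\begin{equation}\label{eq_arrival}
\Box_{V(x)}w=0,\qquad\text{where }V(x)=\Pi\cap Du(x)^\perp.
\end{equation}
Let $g|_\Z$ have a strict local maximum at $X=(x,t)$. As $\beta\to\infty$, the function $g+\beta\sigma w$ has local maxima on $\K$ at points $X_\beta=(x_\beta,t_\beta)\to X$. By Lemma \ref{lem_basic}(a), at $X_\beta$ we have
\[
\Box_{S_\beta}g+\beta\sigma\Box_{S_\beta}w\ge0,\qquad\text{where }S_\beta=\Pi\cap\left(\sigma Du+\beta^{-1}Dg\right)^\perp.
\]
Write $V_\beta=V(x_\beta)$. Only the component of $Dg$ in $V_\beta$ tilts $S_\beta$ away from $V_\beta$. So for large $\beta$ we have
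\[
|P_{S_\beta}-P_{V_\beta}|\le C\beta^{-1}|P_{V_\beta}Dg|,
\]
where $C$ depends only on $|Du(x)|$. Together with \eqref{eq_arrival} this yields $\Box_{S_\beta}g\ge-C|P_{V_\beta}Dg|$, where $C$ now also depends on $D^2u$ near $x$, but not on $g$. Letting $\beta\to\infty$ gives \eqref{eq_drift} with $V=V(x)$.

\emph{Step 3: conclusion.} We return to the original $\N$ and $\K$. Let $\tau_*=\sup\{\tau:m(\tau)=0\}$. Since $m(\tau)\le C$, Step 2 shows that $\tau_*>-\infty$. If $\tau_*=\infty$ we are done, so assume that it is finite. By \eqref{eq_sphere}, we have $d\le\sqrt{2n(t-\tau_*)}$ on $\K\cap\{t\ge\tau_*\}$. Hence \eqref{eq_w} gives $m(\tau)\to0$ as $\tau\searrow\tau_*$. By Step 2, this forces $\tau_*\ge T_e$. Therefore $\K\cap\{t\le T_e\}\subseteq\N$.

It remains to exclude points $X_0=(x_0,t_0)\in\K$ with $t_0>T_e$. By \ref{M_sing}, $K_{T_e}$ lies in an affine subspace $\Gamma$ of dimension at most $n-1$. Thus
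\[
f=\dist(x,\Gamma)^2+2(t-T_e)-\tfrac1{2n}q_{X_0}
\]
satisfies $\Box_Sf\le0$ for all $S$. By \eqref{eq_sphere}, $\dist(x,\Gamma)$ is bounded on $\K\cap\{T_e\le t\le t_0\}$, so on this set $f\to-\infty$ as $|x|\to\infty$. On $K_{T_e}$ we have $f\le t_0-T_e$, whereas $f(X_0)\ge2(t_0-T_e)$. This contradicts Lemma \ref{lem_max} (maximum principle).
\end{proof}

\section{Applications}\label{sec_app}

\subsection{Mean-convex neighborhoods}

\begin{proof}[Proof of Theorem \ref{thm_nbd}]
The statements about limit flows and nearby singularities follow from Corollary \ref{cor_limit} (limit flows). By Lemma \ref{lem_cont} (continuity), we moreover have:
\begin{itemize}
\item[($*$)] If $X_j\in\M$, $X_j\to X_0$, $0<s_j\to0$ and $\rho(X_j)\le s_j$, then $\D_{1/s_j}(\M-X_j)$ subconverges to a model flow. If $\rho(X_j)=s_j$, then the origin is a regular point of it.
\end{itemize}
Since $\rho(X_0)=0$ and model flows have $H>0$, it follows that $\mathbf H\ne0$ at regular points near $X_0$. This proves (a).

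For $X=(x,t)$ and $X'=(x',t')$ in $\M$ close to $X_0$, we have
\begin{equation}\label{eq_time}
|t-t'|^{1/2}\le C\left(|x-x'|+\rho(X)\right).
\end{equation}
Otherwise, ($*$) with $s_j=|t_j-t_j'|^{1/2}$ would give a model flow containing $(0,0)$ and one of $(0,\pm1)$, contradicting \ref{M_graph}.

Suppose that $X_j\ne X_j'$ in $\M$ converge to $X_0$ and have the same spatial position. By \eqref{eq_time}, $\rho(X_j)>0$, and we apply ($*$) with $s_j=\rho(X_j)$. By \eqref{eq_time} and \ref{M_graph}, the rescaled points $X'_j$ converge to the origin. There the convergence is smooth and $\mathbf H\ne0$. So for large $j$ the spatial projection is an embedding on the rescaled flows in a fixed neighborhood of the origin, a contradiction. Hence, for a small compact neighborhood $U$, the set $\M\cap U$ is the graph of a function $u$ over a compact set $W$. The graph is compact, so $u$ is continuous.

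Finally, let $x_j\in W$, $x_j\to x_0$ and $r_j\to0$. Apply ($*$) with $X_j=(x_j,u(x_j))$ and $s_j=\max\{r_j,\rho(X_j)\}$, and let $\Pi$ be the plane of the limit. By \eqref{eq_time} and \ref{M_graph}, $s_j^{-1}(W-x_j)$ subconverges to $\Pi$ in the local Hausdorff sense. If $r_j/s_j\to0$, then the origin is a regular point, and this convergence is smooth near $0$. In either case, $r_j^{-1}(W-x_j)$ subconverges to $\Pi$. Thus $W$ is Reifenberg flat near $x_0$ with arbitrarily small constant, and (b) follows from Reifenberg's topological disk theorem \cite{Re}.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
Truncate $\K$ at time $T$. By \eqref{eq_sphere}, all the sets $\K$ under consideration lie in a fixed compact set, on which $d$ and $\rho$ are bounded. The flow $\M$ has finite entropy by monotonicity.

We first treat small times. Let $s(x,t)=\dist(x,M_t)$. Choose $\tau,s_0>0$ such that $\M$ is smooth on $[0,2\tau]$ and Lemma \ref{lem_dist} (distance function) applies there. By \eqref{eq_sphere}, after decreasing $\tau$ we have $s<s_0$ on $\K\cap\{t\le\tau\}$ whenever $\delta\le s_0/2$. By Lemma \ref{lem_basic}(a),(b) and \eqref{eq_dist} with $a=0$, for a large constant $C_0$ the function $e^{-C_0t}s$ cannot have a positive maximum on $\K\cap\{t\le\tau\}$ at a positive time. Hence
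\begin{equation}\label{eq_short}
d\le C\delta\qquad\text{on }\K\cap\{t\le\tau\}.
\end{equation}
For $\delta>s_0/2$ this holds trivially.

Because of \eqref{eq_short}, it suffices to find $L=L(\M,T,p)$ such that $e^{-Lt}d\rho^p$ never attains a positive maximum over $\K$ at a time $t>\tau$. Suppose towards a contradiction that this happens for $L_j\to\infty$ and sets $\K^j$, at points $X_j=(x_j,t_j)$. Truncate $\K^j$ at time $t_j$, and write $\hat d_j=d(X_j)$ and $\hat\rho_j=\rho(X_j)$. Then $0<\hat d_j\le\hat\rho_j$, and
\begin{equation}\label{eq_pick}
d\rho^p\le e^{-L_j(t_j-t)}\,\hat d_j\hat\rho_j^{\,p}\qquad\text{on }\K^j.
\end{equation}
After passing to a subsequence, $X_j\to X_\infty=(x_\infty,t_\infty)$ with $t_\infty\in[\tau,T]$. There are three cases.

\emph{Case 1: $X_\infty\notin\M$.} For a small fixed $\eta>0$, \eqref{eq_sphere} gives points of $\K^j$ at time $t_j-\eta$ at which $\rho\ge d\ge d(X_\infty)/2$. For large $j$ this contradicts \eqref{eq_pick}.

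\emph{Case 2: $X_\infty$ is a regular point.} Then $\hat d_j\to0$, and $\rho$ is bounded below near $X_\infty$. By \eqref{eq_pick} and Proposition \ref{prop_lin} (linearization), the upper limit $v$ of the functions $d/\hat d_j$ on $\K^j$ is a bounded Jacobi subsolution near $X_\infty$. It satisfies $v(X_\infty)\ge1$, and $v=0$ for $t\ne t_\infty$. For a large constant $\beta$, the function $v-\beta|x-x_\infty|^2$ has a local maximum at some point $Y$ with $v(Y)\ge1$. Since $v$ vanishes off the time slice of $Y$, this point is also a local maximum of $v-\beta|x-x_\infty|^2-\gamma t$ for every $\gamma\in\R$. Hence $\gamma-2n\beta\le|A|^2v(Y)$ for all $\gamma$, which is absurd.

\emph{Case 3: $X_\infty$ is a singular point.} Then $X_\infty$ is cylindrical and $\hat\rho_j\to0$. By Corollary \ref{cor_limit} (limit flows) and Lemma \ref{lem_cont} (continuity), the flows $\M^j=\D_{1/\hat\rho_j}(\M-X_j)$ subconverge to a model flow $\N$ with $\rho_\N(0)=1$. The sets $\tilde\K^j=\D_{1/\hat\rho_j}(\K^j-X_j)$ contain the origin, lie in $\{t\le0\}$, and are weak set flows for $t>-\tau/\hat\rho_j^2$. Set $\delta_j=\hat d_j/\hat\rho_j\in(0,1]$. By \eqref{eq_pick}, the distance and the scale of $\M^j$ satisfy
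\[
d_j\rho_j^p\le\delta_j\quad\text{on }\tilde\K^j,\qquad d_j(0)=\delta_j.
\]
We may assume that $\delta_j\to\delta_\infty$.

If $\delta_\infty>0$, then a subsequential limit of $\tilde\K^j$ is a weak set flow in $\R^N\times\R$ on which $d_\N\rho_\N^p\le1$. It contains the origin, where $d_\N=\delta_\infty>0$. This contradicts Theorem \ref{thm_L2} (Liouville theorem for weak set flows).

If $\delta_\infty=0$, then the origin is a regular point of $\N$, so $T_e>0$. By Proposition \ref{prop_lin} (linearization) with $U=\{t<T_e\}$, the upper limit $v$ of the functions $d_j/\delta_j$ on $\tilde\K^j$ is a Jacobi subsolution on the regular part of $\N$. It satisfies $v\le\rho_\N^{-p}$, $v(0)\ge1$, and $v=0$ for $t>0$. This contradicts Theorem \ref{thm_L1} (Liouville theorem for Jacobi subsolutions), and finishes the proof.
\end{proof}

\subsection{Uniqueness of weak flows}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
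By \eqref{eq_sphere}, the singular set of a flow starting from $M$ is compact in compact time intervals. So by Theorem \ref{thm_nbd}(a), if all singularities up to some time are cylindrical, then the same holds up to a slightly later time. This proves the last assertion.

Theorem \ref{thm_stab} (stability) with $\delta=0$, applied to the level set flow, gives $F_t(M)\subseteq M_t$ for $t\le T$. The opposite inclusion is \cite[Thm. 5.4]{AS}. This proves (a).

Let $\M'=\{\mu'_t\}$ be another flow starting from $M$. Let $t_*\in(0,T]$ be maximal such that $\mu_t=\mu_t'$ for all $t<t_*$. Densities, and tangent flows at negative times, depend only on the past. By unit-regularity, all singularities of $\M'$ up to and including time $t_*$ are therefore cylindrical. Hence both flows have only cylindrical singularities up to some time $t_*+\eta$. Applying Theorem \ref{thm_stab} twice, with the roles of the flows exchanged, we get $M_t=M_t'$ for $t\le t_*+\eta$.

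At a cylindrical singularity the density is not an integer, so no tangent flow splits off $\R^n$. By \ref{P_strat}, the singular part of $M_t$ is $\Hh^n$-null for $t\le t_*+\eta$. Since the area ratios are bounded, it is also $\mu_t$-null. The same holds for $\M'$. Thus $\mu_t=\Hh^n\llcorner M_t=\mu_t'$ for $t\le t_*+\eta$. It follows that $t_*=T$, and that the flows agree on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_wp}]
The classical evolutions of $M^j$ exist on a common time interval, where they converge smoothly to that of $M$. By Theorem \ref{thm_unique} (uniqueness), $\M^j$ agrees with the classical evolution on this interval. The entropies are uniformly bounded. So every subsequential limit of $\M^j$ is a flow starting from $M$, and thus equals $\M$.

By Lemma \ref{lem_max} (maximum principle), applied to $|x|^2+2nt$, the flows $\M^j$ lie in a fixed compact subset of space-time. By \ref{P_cpt}, any sequence of singular points of $\M^j$ therefore subconverges to a singular point of $\M$. Corollary \ref{cor_limit}(c) shows that for large $j$ all singularities of $\M^j$ are cylindrical, and Theorem \ref{thm_unique} applies to $\M^j$.
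\end{proof}

\end{document}
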